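\documentclass{amsart}

\title[Generic stability of the rotation set]{Generic stability of the rotation set\\ of area-preserving toral diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}

\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\li}{\tilde}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{abstract}
We prove that for an open and dense set of area-preserving $C^1$ diffeomorphisms of the two-torus isotopic to the identity, the rotation set is a polygon with rational vertices and does not change under $C^0$-small perturbations. The corresponding statement was known for homeomorphisms. Our proof passes through piecewise affine maps: we show that the orbits responsible for the boundary of the rotation set can be made hyperbolic, that they carry no entropy, and hence that they can be moved off the singularities.
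\end{abstract}

\maketitle

\section{Introduction}

Let $\T^2=\R^2/\Z^2$ and let $\pi\colon\R^2\to\T^2$ be the projection. We write $\Ho$ for the space of homeomorphisms of $\T^2$ isotopic to the identity, with the $C^0$ topology, and $\Di$ for the set of area-preserving $C^1$ diffeomorphisms in $\Ho$, with the $C^1$ topology.

If $\li f$ is a lift of $f\in\Ho$, the limits of the sequences $(\li f^{n_k}(z_k)-z_k)/n_k$ with $n_k\to\infty$ form a compact convex set \cite{MZ}, the \emph{rotation set} $\rho(f)$. Nearby maps will always be given nearby lifts. We call $\rho(f)$ \emph{stable} if $\rho$ is constant on a neighborhood of $f$ in $\Ho$.

Two problems about this set are to describe its shape and to describe its dependence on $f$. Every rational polygon occurs \cite{Kw1}, and so do sets with infinitely many extremal points \cite{Kw2,BCH}. It is then natural to ask what happens for a typical map.

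For homeomorphisms the answer is known. Passeggi \cite{Pa} proved that the generic rotation set is a stable rational polygon. Guih\'eneuf and Koropecki \cite{GK} proved the same in the area-preserving setting, and showed that a stable rotation set is always a rational polygon. For diffeomorphisms the results we know of are partial. Guih\'eneuf \cite{Gu}, answering a question of Addas-Zanata \cite{AZ1}, showed that a rotation set with an irrational extremal point can be changed by a $C^1$-small perturbation. This gives no information on the generic map, since the perturbation may create new irrational extremal points. Addas-Zanata and Le Calvez \cite{AL} established mode locking at a given rational vector in generic area-preserving families. Addas-Zanata \cite{AZ2} obtained $C^r$-generic stability for twist maps in a Dehn twist class, where the rotation set is an interval and depends monotonically on a translation parameter.

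In this article we settle the $C^1$ problem in the area-preserving setting.

\begin{theorem}\label{main}
The diffeomorphisms with a stable rotation set form an open and dense subset of $\Di$. For each of them, the rotation set is a convex polygon with rational vertices and nonempty interior.
\end{theorem}

The $C^0$ proofs rest on Axiom A \cite{Pa} or on the genericity of shadowing \cite{GK}. No element of $\Di$ satisfies Axiom A, and a generic one has a dense set of elliptic periodic points \cite{Ne}. We do not know whether Theorem~\ref{main} holds in the $C^r$ topology for $r\ge2$.

\begin{coro}\label{cor}
If $\rho$ is constant on a neighborhood of $f$ in $\Di$, then $\rho(f)$ is a rational polygon. Moreover, for every $f$ in an open and dense subset of $\Di$ there are $\eps,C>0$ such that all $\eps$-pseudo-orbits $(z_n)$ of $\li f$ satisfy $d(z_n-z_0,n\rho(f))\le C$ for all $n\geq 0$.
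\end{coro}

To prove the theorem we attach to each $g\in\Ho$ a compact invariant set $K(g)$, defined in Section~\ref{sec:main}. It is what remains after removing the open sets that are avoided, for a robust topological reason, by the orbits moving fastest in some direction. Hyperbolicity is needed only on this set.

\begin{prop}\label{crit}
Let $g\in\Ho$ be a local $C^1$ diffeomorphism near $K(g)$, and assume that $K(g)$ is a hyperbolic set. Then $\rho(g)$ is stable and is a rational polygon.
\end{prop}

We reach this situation through maps that are not differentiable. Call $g\in\Ho$ \emph{piecewise affine} if it preserves area and $\T^2$ is a finite union of small closed convex polygons $Z_a$ with disjoint interiors, the \emph{pieces}, on each of which $g$ is affine, with linear part $A_a$. Let $\Sigma(g)$ be the subshift formed by all the sequences $(\omega_j)_{j\in\Z}$ for which some $x\in K(g)$ satisfies $g^j(x)\in Z_{\omega_j}$ for all $j$. We say that $g$ is \emph{piecewise hyperbolic} if there are $C,\chi>0$ such that
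\[\|A_{\omega_{n-1}}\cdots A_{\omega_0}\|\ge C^{-1}e^{\chi n}\qquad(\omega\in\Sigma(g),\ n\ge1).\]

\begin{prop}\label{hyp}
Let $f\in\Di$ and $\delta>0$. There is a piecewise affine and piecewise hyperbolic map $g$ which is a uniform limit of elements of $\Di$ that are $\delta$-close to $f$ in the $C^1$ topology.
\end{prop}

Such a map may still fold unstable segments along the sides of its pieces. The last step takes $K(g)$ away from these sides.

\begin{prop}\label{sing}
Let $g$ be piecewise affine and piecewise hyperbolic, and let $\eps>0$. There is a map $h$, which is a uniform limit of elements of $\Di$ that are $\eps$-close to the identity in the $C^1$ topology, such that $g\circ h$ is affine near each point of $K(g\circ h)$ and this set is hyperbolic.
\end{prop}

Several ideas are borrowed. The markers of Lemma~\ref{markers} go back to Krieger \cite{Kr}, and their use in $C^1$ dynamics to Bonatti and Crovisier \cite{BC}. Lemma~\ref{growth} is in the spirit of the large derivative property of \cite{BCW}. The rectangles in Lemma~\ref{entropy} are a piecewise affine version of Katok's horseshoes \cite{Ka}; compare \cite{Bu}. Passing through zero entropy on the way to periodicity is a strategy from ergodic optimization \cite{Co}.

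\section{Proofs of the main results}\label{sec:main}

Let $g\in\Ho$, $\theta\in\R^2\setminus\{0\}$ and $c\in\R$, and put $\varphi(z,n)=\la\li g^n(z)-z,\theta\ra-cn$. An orbit segment $(z_j)_{0\le j\le n}$ of $\li g$ is a \emph{$(\theta,c)$-record} if $\varphi(z_0,n)\ge\varphi(z,m)$ for all $z\in\R^2$ and $0\le m\le n$. If $\la v,\theta\ra>c$ for some $v\in\rho(g)$, then $\varphi$ is unbounded above, so there are arbitrarily long records. As $\varphi$ is additive along orbits, every record satisfies
\begin{equation}\label{fast}
\la z_j-z_0,\theta\ra\ge cj,\qquad \la z_n-z_j,\theta\ra\ge c(n-j).
\end{equation}

An open set $O\subset\T^2$ is a \emph{hole} of $g$ if there are a neighborhood $\mathcal V$ of $g$ in $\Ho$ and a finite set $F\subset\Q^2$ such that, for every $g'\in\mathcal V$:
\begin{itemize}
\item $F\subset\rho(g')$;
\item for every $\theta\neq0$ and $c>\max_{v\in F}\la v,\theta\ra$ there is $j_0$ such that each $(\theta,c)$-record $(z_j)_{0\le j\le n}$ of $g'$ satisfies $\pi(z_j)\notin O$ for $j_0\le j\le n-j_0$.
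\end{itemize}
We define $K(g)$ as the set of points whose full orbit meets no hole of $g$. It is compact and invariant. A hole of $g$ is a hole of all nearby maps, so $K$ is upper semicontinuous: if $g_n\to g$ in $\Ho$, every limit of points $x_n\in K(g_n)$ lies in $K(g)$.

\subsection{Proof of Proposition \ref{crit}}
By the shadowing lemma there is $\eps>0$ such that every periodic $\eps$-pseudo-orbit in $K(g)$ is shadowed by a hyperbolic periodic orbit with the same period and the same integer displacement. Take $\eta\ll\eps$ and a finite $\eta$-dense set $E\subset K(g)$, and lift each $a\in E$ to a point $\li a$. Draw an edge from $a$ to $b$, with label $u\in\Z^2$, whenever $\|\li g(\li a)-\li b-u\|<\eps$. The average label of a simple cycle of this graph is the rotation vector of a hyperbolic periodic orbit. Such an orbit has nonzero index, so this vector lies in $\rho(g')$ for all $g'$ near $g$ in $\Ho$.

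By compactness there are finitely many holes and an integer $n_0$ such that, for $g'$ near $g$, a point whose $g'$-orbit avoids these holes during $[-n_0,n_0]$ is $2\eta$-close to $E$. Let $P$ be the convex hull of the sets $F$ of these holes and of the average labels of the simple cycles. It is a rational polygon, and $P\subset\rho(g')$ for $g'$ near $g$.

Suppose that $\rho(g')\not\subset P$. Choose $\theta$ and $c$ with
\[\max_{v\in P}\la v,\theta\ra<c<\max_{v\in\rho(g')}\la v,\theta\ra,\]
and a long $(\theta,c)$-record of $g'$. Apart from boundedly many points at each end, it avoids our holes, so it follows a walk in the graph. A walk decomposes into simple cycles and one simple path. Hence $\la z_n-z_0,\theta\ra\le n\max_{v\in P}\la v,\theta\ra+O(1)$, which contradicts \eqref{fast} for large $n$. Thus $\rho(g')=P$. \qed

\subsection{Proof of Theorem \ref{main}}
Openness is clear. Given $f\in\Di$, take $g$ from Proposition~\ref{hyp} and then $h$ from Proposition~\ref{sing}. By Proposition~\ref{crit}, $\rho$ is a constant rational polygon on an open neighborhood of $g\circ h$ in $\Ho$. This neighborhood contains elements of $\Di$ whose $C^1$ distance to $f$ is $O(\delta+\eps)$. So the maps whose rotation set is a stable rational polygon are dense in $\Di$. In particular every stable rotation set of an element of $\Di$ is a rational polygon.

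Finally, let $v_0$ be the mean displacement of $\li f$ with respect to area. The rotation set of $\li f+v$ contains $v_0+v$ \cite{MZ}. If $\rho(f)$ is stable, it therefore contains a neighborhood of $v_0$. \qed

\subsection{Proof of Corollary \ref{cor}}
The first claim follows from the density in Theorem~\ref{main}. The second follows from Theorem~\ref{main} and \cite[Proposition 5]{GK}, which gives this bound for every homeomorphism whose rotation set cannot be enlarged by $C^0$-small perturbations. \qed

\section{Holes of generic diffeomorphisms}

To a $(\theta,c)$-record $(z_j)_{0\le j\le n}$ of a map $g'$ we associate the sets
\[R_j=\li g'^{\,j}\{z:\la z-z_0,\theta\ra<0\},\qquad T_j=\li g'^{\,j-n}\{z:\la z-z_n,\theta\ra>0\}.\]
They are open, path-connected and unbounded, and $z_j$ lies in the closure of each. They are disjoint, because $z_0$ maximizes $\varphi(\cdot,n)$. All our holes come from forcing $R_j$ and $T_j$ to meet.

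Let $S$ be a vertical strip in a topological rectangle $D\subset\R^2$. We say that a map $G$ \emph{stretches $S$ across $D$} if, in a chart in which $D=[-1,1]^2$, we have $G(S)\subset\R\times(-1,1)$ and the left and right sides of $S$ are sent to different components of $\{|x|>1\}$. This is a $C^0$-open condition. It implies that the image of each horizontal crossing of $S$ (a path joining its left and right sides) contains a horizontal crossing of $D$.

\begin{lemma}\label{slow}
Suppose that $G=\li g^q-u$, with $u\in\Z^2$, stretches $S$ across $D$. Let $g'$ be close to $g$ and $G'=\li g'^{\,q}-u$. Then $u/q\in\rho(g')$. Moreover, fix $k\geq 0$, $C>0$ and $c>\la u/q,\theta\ra$. If $j$ is large enough, then for every $(\theta,c)$-record of $g'$ with $d(z_j,D)\le C$ there is a horizontal crossing $\gamma\subset G'(S)$ of $D$ such that $G'^k(\gamma)\cap R_j=\emptyset$.
\end{lemma}

\begin{proof}
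The Poincar\'e--Miranda theorem gives a fixed point of $G'$ in $S$. Iterating the stretching property gives a horizontal crossing $\gamma\subset G'(S)$ whose first $j$ preimages under $G'$ lie in $D$. For $y\in G'^k(\gamma)$ we then have $\li g'^{-j}(y)=z_j-ju/q+O(1)$. By \eqref{fast},
\[\la\li g'^{-j}(y)-z_0,\theta\ra\ge j\,(c-\la u/q,\theta\ra)-O(1)>0,\]
so $y\notin R_j$.
\end{proof}

Reversing time gives the same statement for vertical crossings and $T_j$, when $n-j$ is large.

\begin{lemma}\label{ring}
Let $f\in\Di$, and let $G=\li f^q-u$ fix a point $e$ and saddles $p_i$, $i\in\Z/b\Z$. Assume that there are transverse intersections $y_i\in W^u(p_i)\cap W^s(p_{i+1})$ such that the closed curve made of the unstable arcs $[p_i,y_i]$ and the stable arcs $[y_i,p_{i+1}]$ winds around $e$. Then $\pi(e)$ lies in a hole of $f$.
\end{lemma}

\begin{proof}
Extend each arc slightly at both ends. By the inclination lemma, $W^u(p_i)$ crosses $W^s(p_l)$ transversally for all $i,l$. By the same lemma we can thicken the stable arcs to thin rectangles $S_i$ and the unstable arcs to thin rectangles $U_l$, and find $k$, so that $G^k(S_i)$ and $G^{-k}(U_l)$ are thin strips along long arcs of $W^u(p_{i+1})$ and $W^s(p_l)$ that cross each other. Consequently, for $g'$ near $f$ in $\Ho$, the image under $G'^{2k}$ of any path joining the long sides of $S_i$ inside $S_i$ meets any path joining the long sides of $U_l$ inside $U_l$.

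Take $F=\{u/q\}$. Consider a record of $g'$ with $z_j$ very close to $e$, and with $j$ and $n-j$ large. Lemma~\ref{slow}, applied to thin boxes around the saddles, gives paths disjoint from $R_j$ that run along the unstable arcs and cross the two adjacent rectangles $S_i$.

Take a path $\alpha\subset R_j$ from a point near $e$ to a distant point. We claim that $\alpha$ crosses some $S_i$ from one long side to the other. Otherwise each $S_i\setminus\alpha$ contains a path joining the short sides of $S_i$. Together with the previous paths, these contain a loop disjoint from $\alpha$ that winds around one end of $\alpha$ and not around the other, which is absurd.

The point $z_{j+2kq}-2ku$ is also close to $e$, so in the same way $T_{j+2kq}-2ku$ crosses some $U_l$. Thus $R_{j+2kq}$ meets $T_{j+2kq}$, a contradiction. Hence a small neighborhood of $\pi(e)$ is a hole.
\end{proof}

\begin{lemma}\label{generic}
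For $f$ in a residual set $\mathcal G\subset\Di$, each iterate of $f$ has finitely many fixed points, every periodic point in $K(f)$ is hyperbolic, and $K(f)$ is nowhere dense.
\end{lemma}

\begin{proof}
Fix $n$, and consider the condition that for $k\le n$ each fixed point of $f^k$ is nondegenerate, and is either hyperbolic or in a hole. It is open. To see that it is dense, start from a smooth map whose periodic points are hyperbolic or elliptic and are nondegenerate for all iterates \cite{Ze2,Ro}. We treat each of the finitely many elliptic orbits of period at most $n$ as in \cite{Ze1}. A $C^1$-small local perturbation makes the return map, in polar coordinates $(r,\phi)$ of a linear chart, a rotation of large finite order $b$. Compose it with a short-time map of the Hamiltonian $(r-r_0)^2+\beta\cos b\phi$, with $\beta$ small, cut off near the circle $r=r_0$. This creates a ring of $b$ saddles joined by connections. A further small perturbation makes the connections transverse, and Lemma~\ref{ring} applies.

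So, generically, all elliptic periodic points lie in holes. Since an element of $\Di$ is never Anosov, these points are generically dense \cite{Ne}.
\end{proof}

\begin{lemma}\label{markers}
Let $f\in\mathcal G$ and $N\ge1$, and let $U$ be an open neighborhood of the set of points of $K(f)$ of period at most $N$. There are arbitrarily small open disks $V_1,\dots,V_m$, each meeting $K(f)$, and sets $J_i\subset V_i$, with union $J$, such that:
\begin{enumerate}
\item each $J_i$ is a Boolean combination of finitely many iterates of the disks;
\item the visits of an orbit to $J$ are more than $N$ steps apart, and every point of $K(f)\setminus U$ is within $N$ steps of a visit to $J$;
\item no orbit in $K(f)$ meets $\Gamma=\bigcup_i\partial V_i$ at two different times.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $K(f)\setminus U$ by small disks whose closures are disjoint from their first $N$ iterates, and set
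\[J_i=V_i\setminus\bigcup_{l<i}\,\bigcup_{|n|\le N}f^n(J_l).\]
This gives (1) and (2), also after a small perturbation of the disks.

For each $n\geq 1$ and each pair $i,l$, the condition $K(f)\cap\partial V_i\cap f^{-n}(\partial V_l)=\emptyset$ is open among $C^1$ curves. It is also dense. Indeed, move the curves off the fixed points of $f^n$ and make the intersection transverse. An intersection point $x$ can then be moved in any direction by perturbing $\partial V_i$ near $x$ and $\partial V_l$ near $f^n(x)$, and $K(f)$ is nowhere dense. Baire's theorem gives (3).
\end{proof}

We call the visits to $J$ \emph{markers}.

\begin{lemma}\label{growth}
For generic $f\in\Di$, we have $\sup_{n\ge0}\|Df^n(x)\|=\infty$ for every $x\in K(f)$.
\end{lemma}

\begin{proof}
Fix $D>1$. Consider the maps $f$ such that every $x\in K(f)$ satisfies $\|Df^k(f^l(x))\|>D$ for some $k,l\ge0$. They form an open set, by upper semicontinuity. It suffices to show that every $f\in\mathcal G$ is a limit of such maps.

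Take $\tau\ll D^{-2}$ and $m$ with $m\tau>4D^2$. Apply Lemma~\ref{markers} with $N=4m$ and $U$ small. If the disks are small, each $V_i$ satisfies one of two conditions: either $\|Df^k\|>D$ on $V_i$ for some $k\le N$, or $\|Df^k\|\le2D$ on $V_i$ for all $k\le N$. Let $W$ be the union of the $J_i$ for which the first condition fails.

Let $\beta$ be a smooth function supported in the interior of $W$, equal to $1$ on a large compact part of it. For small $\ell\in(2\pi\Z)^{-1}$, the Hamiltonians $\ell^2\beta\sin(y/\ell)$ and $\ell^2\beta\cos(y/\ell)$ have small gradient and Hessian bounded by $2$. Define maps $\phi_0=\id,\phi_1,\dots,\phi_N=\id$ by following the first flow for $m$ steps of duration $\tau$, returning, and doing the same with the second flow. Put
\[f'=f^{k+1}\circ\phi_{k+1}\circ\phi_k^{-1}\circ f^{-k}\quad\text{on }f^k(W),\ 0\le k<N,\]
and $f'=f$ elsewhere. Then $f'\in\Di$. As $\ell\to0$, the map $f'$ tends uniformly to $f$, and its $C^1$ distance to $f$ is $O(\tau D^2)$.

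Inside $\{\beta=1\}$, one of $D\phi_m$ and $D\phi_{3m}$ is a shear of size at least $m\tau/\sqrt2$. Since $f'^k=f^k\circ\phi_k$ on $W$, we get $\|Df'^k\|>D$ there for $k=m$ or $k=3m$. At the markers outside $W$ we have $f'^k=f^k$ for $k\le N$, and the same inequality holds for some $k$.

Every forward orbit in $K(f)$ eventually avoids $\Gamma$. It then either enters the interior of some $J_i$, or converges to a saddle while staying away from the perturbation. By compactness and upper semicontinuity, $f'$ has the required property if $\{\beta=1\}$ is large enough and $\ell$ is small.
\end{proof}

\section{Piecewise affine maps and hyperbolicity}

A $C^1$ function $S$ on $\R^2$ with periodic gradient and small bounded Hessian generates an area-preserving homeomorphism $(x,y)\mapsto(X,Y)$ of $\T^2$, by
\[X=x+\partial_2S(x,Y),\qquad y=Y+\partial_1S(x,Y).\]
Every smooth area-preserving map near the identity arises in this way. Mollifying $S$ approximates the map uniformly by smooth ones, and replaces the Hessian by local averages of itself.

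Let $B$ be the Zwart--Powell box spline \cite{BHR}. It is a compactly supported $C^1$ function which is quadratic on each triangle of the mesh obtained by cutting unit squares along their diagonals. On each triangle the integer translates of $B$ span all polynomials of degree at most two. If $S$ is smooth, the splines $\sum_kS(\ell k)B(z/\ell-k)$ converge to $S$ as $\ell\to0$, together with their first and second derivatives, and they equal $S$ inside any region where $S$ is affine.

We call a map generated by such a spline, with $1/\ell\in\Z$, a \emph{spline map of mesh $\ell$}. It is piecewise affine. Its pieces correspond to the triangles, and a small enough ball meets at most $8$ of them.

Every $f\in\Di$ is a $C^1$ limit of smooth elements of $\Di$ \cite{Ze2}. Each of these is isotopic to the identity through area-preserving maps \cite{Mo}, so it is a product of maps near the identity. Replacing the factors by spline maps gives a piecewise affine map $f_1$, uniformly close to $f$, whose derivative on each piece is as close as we wish to $Df$. Mollifying the factors approximates $f_1$ uniformly by smooth maps that are $C^1$-close to $f$.

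\begin{lemma}\label{avoid}
There is $\kappa>0$ with the following property. Let $E\subset\T^2$, let $\delta>0$ be small, and let $M\ge1$. To each triangle of the mesh $\ell$ at distance at least $3\ell$ from $\T^2\setminus E$, attach at most $M$ pairs of directions. Then there is a spline map $h$ of mesh $\ell$, equal to the identity outside the $5\ell$-neighborhood of $E$, with $\|h-\id\|\le\ell$ and $\|Dh-I\|\le\delta$, such that on the piece corresponding to each of these triangles
\[\angle(Dh\cdot e,e')\ge\kappa\delta/M\quad\text{for all attached pairs }(e,e').\]
\end{lemma}

\begin{proof}
Let $S=\ell^2\sum_kc_kB(z/\ell-k)$, where the $c_k$ with $\ell k\in E$ are independent and uniformly distributed in $[-\kappa_0\delta,\kappa_0\delta]$, for a small absolute constant $\kappa_0$, and the other $c_k$ vanish. On each of the given triangles, the Hessian is a surjective linear function of boundedly many random coefficients. The direction $Dh\cdot e$ is a submersive function of the Hessian, with uniform bounds. So the required inequalities fail on this triangle with probability $O(\kappa)$. Each such event is independent of the family of all but boundedly many of the others. For $\kappa$ small, the Lov\'asz local lemma \cite{AS} gives a choice for which none of them occurs.
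\end{proof}

For $A\in SL(2,\R)$ with $\|A\|>1$, let $s(A)$ be its most contracted direction and let $u(A)=s(A^{-1})$. A sequence $A_1,\dots,A_m$ is \emph{$\Lambda$-aligned} if the angles $\alpha_n=\angle(u(A_n),s(A_{n+1}))$ satisfy
\[\alpha_n\min(\|A_n\|,\|A_{n+1}\|)\ge\Lambda\quad\text{for all }n.\]
We use the avalanche principle \cite{GS} in the following form.

\begin{lemma}\label{aval}
There is $C_0$ such that, if $A_1,\dots,A_m$ is $\Lambda$-aligned with $\Lambda\ge 2C_0$ and $m\geq2$, then the products $P_n=A_n\cdots A_1$ satisfy
\[\|P_m\|\ge\|A_1\|\prod_{n=2}^m\frac{\alpha_{n-1}\|A_n\|}{4}\ge(\Lambda/C_0)^m,\qquad \angle(s(P_m),s(P_n))\le(\Lambda/C_0)^{-n}.\]
The symmetric estimate holds for the direction $u$.
\end{lemma}

\begin{proof}
If $A,A'$ is an aligned pair with angle $\alpha$, singular value decompositions give $\|A'A\|\ge\alpha\|A\|\|A'\|/2$ and
\[\angle(s(A'A),s(A))=O(\alpha^{-1}\|A\|^{-2}),\qquad \angle(u(A'A),u(A'))=O(\alpha^{-1}\|A'\|^{-2}).\]
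Apply this inductively to the pairs $P_n,A_{n+1}$, whose angle is at least $\alpha_n/2$.
\end{proof}

We will also use that, if $Q$ and $Q'$ have bounded norm and $\|A\|$ is large, then $s(Q'AQ)$ and $u(Q'AQ)$ are $O(\|A\|^{-2})$-close to $Q^{-1}s(A)$ and $Q'u(A)$.

\subsection{Proof of Proposition \ref{hyp}}
We may assume that $f$ satisfies Lemmas~\ref{generic} and~\ref{growth}. Write $K=K(f)$. The map $g$ will be $f_1\circ h_1\circ h_2$, with $f_1$ as above and with $h_1$ and $h_2$ given by Lemma~\ref{avoid} and having derivatives $\delta$-close to $I$. Mollifying all the factors approximates $g$ uniformly by smooth maps at $C^1$ distance $O(\delta)$ from $f$, which is enough.

The meshes can be arbitrarily fine, so $g$ can be as close as we wish to $f$ in $\Ho$. By upper semicontinuity, on every time interval of a prescribed length, an orbit in $K(g)$ then stays close to an orbit in $K$. In what follows, the derivative at a point on the boundary of several pieces may be taken on any of them.

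\medskip\noindent\emph{Step 1: cutting orbits into blocks.}
Let $\Lambda=8^{10}C_0$, $\alpha=\kappa\delta$ and $D=100\Lambda/\alpha$. By compactness there is $N$ such that $\max_{k\le N}\|Df^k(x)\|>4D^2$ for all $x\in K$.

The points of $K$ of period at most $N$ are saddles. Choose a neighborhood $U$ of them so small that an orbit segment in $U$ follows one saddle and preserves cones around its eigendirections. Then we can choose $n_1>N$ with the following property. Suppose that two consecutive orbit segments, of lengths in $[n_1,2n_1]$, lie in $U$ except possibly within $N$ steps of the beginning of the first and of the end of the second. Then their derivatives have norm at least $D$ and form a $100\Lambda$-aligned pair.

Apply Lemma~\ref{markers} with disks so small that two conditions hold on each $V_i$. First, the norms $\|Df^n\|$ with $n\le3n_1$ vary by a factor less than $2$. Second, $\|Df^{k(i)}\|>4D^2$ for some $k(i)\le N$. Cut each orbit of $K$ at its markers, and treat the gaps between markers as follows.
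\begin{itemize}
\item Suppose that the gap starts in $J_i$ and has length $n\le3n_1$. If $\|Df^n\|\ge D$ on all of $V_i$, leave it whole. Otherwise $\|Df^n\|\le2D$ on $V_i$, and we cut the gap after $k(i)$ steps. These cuts and the markers are called \emph{sites}.
\item Cut a longer gap, finite or infinite, into segments of lengths in $[n_1,2n_1]$, with length exactly $n_1$ next to a marker. These cuts are not sites.
\end{itemize}
The resulting \emph{blocks} have length at most $3n_1$, and the derivative along each has norm at least $D$. At the cuts that are not sites, the derivatives are already $100\Lambda$-aligned.

There is $L$ such that the disks containing the points $f^n(x)$, $|n|\le L$, determine whether $x$ is a site and, if so, the lengths of the two adjacent blocks. Let $E_1\subset\T^2$ be the set of points that this rule declares to be sites.

\medskip\noindent\emph{Step 2: regular times.}
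At a site, let $A^-$ and $A^+$ be the derivatives of $f$ along the preceding and the following block. Suppose that we insert at the beginning of the following block a matrix $H\in SL(2,\R)$ with
\begin{equation}\label{site}
\|H-I\|\le\delta,\qquad\angle(H\,u(A^-),s(A^+))\ge\alpha/2.
\end{equation}
If this is done at every site, the products along the blocks become $2\Lambda$-aligned. As blocks have bounded length, there is $\delta'\in(0,\delta)$ such that they remain $\Lambda$-aligned when, at each step, we also insert a matrix $\delta'$-close to $I$ and change $Df$ by at most $\delta'$.

Let $\Gamma_r$ be the closed $r$-neighborhood of $\Gamma$, where $r$ will be fixed in Step 3. Call a time $t$ of an orbit in $K(g)$ \emph{regular} if the orbit avoids $\Gamma_r$ during $[t-L,t+L]$. If $g$ is close to $f$, then at regular times the orbit inherits sites and blocks from nearby orbits of $K$. Moreover, a ball around the current point, of radius independent of $g$, is either disjoint from $E_1$ or contained in it. In the second case $A^-$ and $A^+$ are almost constant on that ball.

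Apply Lemma~\ref{avoid} with $E=E_1$, $M=1$, the pairs $(u(A^-),s(A^+))$ and a fine mesh. We obtain $h_1$ such that $Dh_1$ satisfies \eqref{site} at regular sites and equals $I$ at the other regular times. If $f_1$ is close enough to $f$ and $\|Dh_2-I\|\le\delta'$, we conclude:
\begin{itemize}
\item[$(*)$] on every interval of regular times, the derivative of $g$ is a product of $\Lambda$-aligned blocks, up to boundedly many factors at each end.
\end{itemize}

\medskip\noindent\emph{Step 3: visits to $\Gamma_r$.}
Let $m$ be a large integer. Below, $C$ denotes constants independent of $m$, $r$, $f_1$ and the meshes. Let $L'=10(L+mn_1)$. By Lemma~\ref{markers}(3), we can fix $r$ so that the visits to $\Gamma_{2r}$ of any orbit in $K(g)$ are more than $2L'$ steps apart, provided that $g$ is close enough to $f$. Next fix $f_1$ and $h_1$. The map $h_2$ will be supported in $\Gamma_{2r}$.

Suppose that an orbit visits $\Gamma_r$ at time $0$. Let $B^+$ be its derivative from time $0$ to the end of the $m$-th following regular block, omitting the initial factor $Dh_2$. Let $B^-$ be its derivative from the beginning of the $m$-th preceding regular block to time $0$. These products involve only $f_1$ and $h_1$. By $(*)$ and Lemma~\ref{aval}, $\|B^\pm\|\ge8^{10m}/C$.

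If $f_1$ and $h_1$ were chosen close enough to $f$ and to the identity, then up to an error as small as we wish, $B^\pm$ are determined by a nearby orbit of $K$ and by the pieces of $h_1$ that are visited. Those pieces matter only at the irregular times and at the sites. Take the mesh of $h_2$ much finer than that of $h_1$. The orbits that start near one of its triangles then stay so close to each other during $[-L',L']$ that we may use the same blocks for all of them, and at each time they meet at most $8$ pieces of $h_1$. So, up to the small error, they produce at most $M=C\,8^{2m}$ pairs $(u(B^-),s(B^+))$. Lemma~\ref{avoid}, applied with $E=\Gamma_{3r/2}$ and $\delta'$, gives $h_2$ such that at every visit to $\Gamma_r$
\[\angle(Dh_2\cdot u(B^-),s(B^+))\ge8^{-2m}/C.\]

Now cut the orbit at its visits to $\Gamma_r$. Between two consecutive visits there are $m'\ge m$ regular blocks. By $(*)$ and Lemma~\ref{aval}, the corresponding product has norm at least $8^{10m'}/C$. Its directions $s$ and $u$ are within $C\,8^{-10m}$ of those given by its first and last $m$ blocks. For $m$ large, these long products are therefore aligned, and each contributes a factor at least $8^{10m'-2m}/C\ge8^{m'}$ in Lemma~\ref{aval}.

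The incomplete products at the two ends of an orbit segment are treated in the same way if they contain $m$ regular blocks, and have bounded norm otherwise. A segment with no visit to $\Gamma_r$ is covered by $(*)$. Since blocks have bounded length, the derivative grows exponentially, with uniform constants, along all orbits in $K(g)$. \qed

\section{Entropy and the singular set}

Let $g$ be piecewise affine and piecewise hyperbolic. Then the matrices $A_a$ have a continuous hyperbolic splitting $E^s\oplus E^u$ over $\Sigma(g)$ \cite{Yo}. The splitting persists, with uniform constants, for slightly perturbed matrices and for all sequences whose words of some fixed large length occur in $\Sigma(g)$. In particular, if $h$ is a spline map whose generating function has small gradient and Hessian, then $g\circ h$ is piecewise hyperbolic, with uniform constants. We call such an $h$ \emph{small}.

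Fix lifts of the pieces. Two consecutive symbols $a,b$ determine an affine map $g_{ab}$ of $\R^2$, namely the lift of $g|_{Z_a}$ that takes the lift of $Z_a$ to a set meeting the lift of $Z_b$. For a sequence $\omega$ as above, the recurrence $x_{j+1}=g_{\omega_j\omega_{j+1}}(x_j)$ has a unique bounded solution $(x_j(\omega))$, the \emph{formal orbit} of $\omega$. When $\omega\in\Sigma(g)$, it projects to the true orbit. There are $C,\chi>0$ such that, if $\omega$ and $\omega'$ agree on $[-n,n]$, then
\begin{equation}\label{holder}
\|x_0(\omega)-x_0(\omega')\|\le Ce^{-\chi n}.
\end{equation}

We will use families $g_c=g\circ h_{c'}\circ h_{c''}$, where $c=(c',c'')$ lists the coefficients of two spline maps with a common mesh. A symbol is now a choice of a piece for each of the three factors. The corresponding piece of $g_c$ may be degenerate or empty, which is harmless. It is defined by finitely many inequalities $\lambda_c\ge0$, whose left-hand sides are affine functions depending analytically on $c$. We call these its \emph{side functions}. Formal orbits $x_j(\omega,c)$ also depend analytically on $c$, with bounds uniform in $\omega$.

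\begin{lemma}\label{trans}
After composing $g$ with finitely many arbitrarily small spline maps, we can find a mesh, a ball $\mathcal B$ around $c=0$ and a subshift of finite type $\Sigma_0$ containing $\Sigma(g_c)$ for all $c\in\mathcal B$, such that the functions
\[c\mapsto\lambda_c(x_0(\omega,c)),\qquad\omega\in\Sigma_0,\quad\lambda\text{ a side function of }\omega_0,\]
have gradients uniformly bounded away from zero on $\mathcal B$.
\end{lemma}

\begin{proof}
Let $L$ be large in terms of the hyperbolicity constants. We first arrange, by induction on $k\le L$, that $g$ is affine near every point of $K(g)$ of period $k$. There are finitely many such points, since each is the fixed point of one of finitely many hyperbolic affine maps. Compose $g$ with a small spline map which is the translation by $v$ near one point of each orbit of least period $k$, and the identity near all the other points of $K(g)$ of period at most $k$. By upper semicontinuity, the new points of period at most $k$ are close to the old ones. Those of smaller period do not change. Each of the others belongs to a finite list of points, and each point of the list is an invertible affine function of $v$. For generic $v$ they avoid the sides of the pieces of $g$. This completes the induction.

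Let $\omega\in\Sigma(g)$, with orbit $(x_j)$, and let $X$ be a Hamiltonian vector field. Perturbing $g$ along $X$ changes the formal orbit, to first order, by the bounded solution of $\xi_{j+1}=A_{\omega_j}(\xi_j+X(x_j))$. We claim that $X\mapsto\xi_0$ is onto $\R^2$.

If $x_0$ has least period $k\le L$, take $X$ supported near $x_0$. Then $\xi_0=(I-A)^{-1}AX(x_0)$, with $A=Dg^k(x_0)$ hyperbolic, and the claim holds. Otherwise, given a unit vector $v=v^s+v^u$, take $X$ supported in tiny balls around $x_{-1}$ and $x_0$, with
\[X(x_{-1})=A_{\omega_{-1}}^{-1}v^s,\qquad X(x_0)=-v^u,\]
and with sup norm comparable to these values. All other visits of the orbit to the balls occur at times $|j|>L/2$. Hence $\xi_0=v+O(e^{-\chi L/2})$, which proves the claim.

By compactness of $\Sigma(g)$, finitely many smooth fields $X$ suffice for all $\omega$. They can be replaced by the Hamiltonian fields of splines of one fine mesh. Thus, at $c=0$, both $x_0$ and $x_1$ are submersive functions of $c'$ alone, and of $c''$ alone.

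A side function coming from $h_{c''}$ is a nonconstant affine function of $x_0$ whose coefficients do not involve $c'$. One coming from $h_{c'}$ or from $g$ can be written as a nonconstant affine function of $x_1$ whose coefficients do not involve $c''$. So the gradient is nonzero at $c=0$ for all $\omega\in\Sigma(g_0)$. Let $\Sigma_0$ consist of the sequences whose words of some large length occur in $\Sigma(g_0)$. Compactness and upper semicontinuity give the lemma for a small ball $\mathcal B$.
\end{proof}

There are countably many periodic sequences. So for almost every $c\in\mathcal B$,
\begin{equation}\label{nonper}
\lambda_c(x_0(\omega,c))\ne0\quad\text{for all periodic }\omega\in\Sigma_0\text{ and all side functions $\lambda$ of }\omega_0.
\end{equation}

\begin{lemma}\label{entropy}
If $c$ satisfies \eqref{nonper}, then $\Sigma(g_c)$ has zero topological entropy.
\end{lemma}

\begin{proof}
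Write $g$ for $g_c$, and suppose that $\nu$ is an ergodic measure on $\Sigma(g)$ with positive entropy. We will find a point of $K(g)$ that lies in a hole.

\medskip\noindent\emph{Almost every orbit avoids the sides.}
Otherwise there is a set $Y$ of positive measure, contained in a long cylinder, on which $\lambda(x_0)=0$ for one side function $\lambda$. Each word $w$ read between two visits to $Y$ gives a periodic sequence $w^\infty\in\Sigma_0$. Its formal point is the fixed point of the hyperbolic affine map $g_w$ associated with $w$.

If the distribution of $x_0$ on $Y$ has an atom, restrict $Y$ to that atom. Then $g_w$ fixes a point of the line $\{\lambda=0\}$. If there is no atom, one of the countably many words $w$ is read from two different points. Then $g_w$ preserves the line, so its fixed point is again on the line. Both cases contradict \eqref{nonper}.

\medskip\noindent\emph{Crossing strips.}
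It follows that $\omega\mapsto x_0(\omega)$ is injective on a set of full measure. The points whose orbits follow the past of $\omega$ form a convex set, which by hyperbolicity is a segment in the direction $E^u(\omega)$. Since the entropy is positive, the conditional measures of $\nu$ given the past have no atoms. Hence $x_0(\omega)$ is almost surely an interior point of this \emph{unstable segment}. Likewise it is an interior point of a \emph{stable segment}.

We can therefore find a set $Y$ of positive measure, affine coordinates and $r>0$ such that, for $\omega\in Y$:
\begin{itemize}
\item $x_0(\omega)$ is much closer to the origin than $r$;
\item $E^u(\omega)$ is almost horizontal and $E^s(\omega)$ is almost vertical;
\item both segments extend to distance at least $r$ on each side of $x_0(\omega)$.
\end{itemize}
Let $D=[-r/10,r/10]^2$. A \emph{return word} is a word $w=\omega_0\dots\omega_{n-1}$, with $n$ large, such that $\omega$ and its $n$-th shift lie in $Y$. It has a displacement $u(w)\in\Z^2$.

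The set $C_w$ of points that follow $w$ is convex. It contains the stable segment at time $0$ and the preimage of the unstable segment at time $n$, hence also their convex hull. So the interior of $C_w$ contains a thin vertical strip $S_w$ of $D$ that $G_w=\li g^n-u(w)$ stretches across $D$. Similarly, the interior of $G_w(C_w)$ contains a thin horizontal strip $S'_w$ of $D$ that $G_w^{-1}$ stretches across $D$ vertically. We take these strips so that $G_w(S_w)\cap D\subset S_w'$ and $G_w^{-1}(S'_w)\cap D\subset S_w$.

For different words of the same length, the sets $C_w$ have disjoint interiors. They are thus ordered from left to right, and the sets $G_w(C_w)$ are ordered from bottom to top. Call $w$ \emph{inner} if, among the return words with the same length and the same displacement, it is neither first nor last in either order.

There are $O(n^2)$ possible displacements, so only $O(n^2)$ return words of length $n$ are not inner. By the Shannon--McMillan--Breiman theorem and the Borel--Cantelli lemma, almost every $\omega\in Y$ begins with only finitely many of them. Hence some $x\in K(g)$ reads four consecutive inner words $w_1,w_2,w_3,w_4$.

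\medskip\noindent\emph{A hole around $x$.}
Let $g'$ be close to $g$. Suppose that a $(\theta,c_*)$-record of $g'$ passes very close to $x$, far from both of its ends. Let $j_1,j_2,j_3$ be the times at which it finishes reading $w_1,w_2,w_3$. At each of these times we work in the lift of $D$ that contains the current point.

The point $z_{j_1}$ lies between the horizontal strips of two return words $w_1^\pm$, and $z_{j_3}$ lies between the vertical strips of two return words $w_4^\pm$. Let $F$ consist of the vectors $u(w)/|w|$ for these four words, and assume $c_*>\max_{v\in F}\la v,\theta\ra$. By Lemma~\ref{slow}, $F\subset\rho(g')$, and $R_{j_1}$ is disjoint from two horizontal crossings of $D$, one above and one below $z_{j_1}$. So a path in $R_{j_1}$ that starts near $z_{j_1}$ and goes far away first leaves $D$ through its left or right side.

Since $w_2$ is inner, this path crosses the vertical strip of a word with the same length and displacement as $w_2$. Therefore $R_{j_2}$ contains a horizontal crossing of the lift of $D$ that contains $z_{j_2}$. The same argument in reverse time, with $w_4^\pm$ and the neighbors of $w_3$, shows that $T_{j_2}$ contains a vertical crossing of that lift. So $R_{j_2}\cap T_{j_2}\ne\emptyset$, which is impossible. Thus $x$ lies in a hole, contradicting $x\in K(g)$.
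\end{proof}

\subsection{Proof of Proposition \ref{sing}}
Take the family given by Lemma~\ref{trans}, and a small parameter $c_0$ satisfying \eqref{nonper}. Let $\Sigma_1\subset\Sigma_0$ be the set of sequences whose words of some large length occur in $\Sigma(g_{c_0})$. By Lemma~\ref{entropy}, we can choose this length so that $\Sigma_1$ has $O(e^{\chi n/2})$ words of length $2n+1$, with $\chi$ as in \eqref{holder}. By upper semicontinuity, $\Sigma(g_c)\subset\Sigma_1$ for all $c$ in a ball $\mathcal B'\subset\mathcal B$ around $c_0$.

Let $\mathcal N$ be the set of $c\in\mathcal B'$ such that $\lambda_c(x_0(\omega,c))=0$ for some $\omega\in\Sigma_1$ and some side function $\lambda$ of $\omega_0$. Choose one sequence $\omega$ for each central word of length $2n+1$ of $\Sigma_1$. By \eqref{holder}, $\mathcal N$ is covered by the sets
\[\{c\in\mathcal B':|\lambda_c(x_0(\omega,c))|\le Ce^{-\chi n}\}.\]
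The functions involved have gradients bounded below and second derivatives bounded above, so each of these sets has measure $O(e^{-\chi n})$. Their total measure is $O(e^{-\chi n/2})$. Letting $n\to\infty$ shows that $\mathcal N$ has measure zero.

For $c\in\mathcal B'\setminus\mathcal N$, every point of $K(g_c)$ lies in the interior of a piece. So $g_c$ is affine near each point of $K(g_c)$, and $K(g_c)$ is a hyperbolic set. The map $g_c$ is the original $g$ composed with finitely many arbitrarily small spline maps. Their product is the required $h$, as one sees by mollifying the generating functions. \qed

\end{document}
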